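\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\ms}{\mathscr}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Bs}{\mathrm{Bs}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Rational factorial Fano threefolds]{On the existence of rational factorial Fano threefolds in every deformation family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a rational sextic double solid that is factorial and has terminal singularities. We then show that each of the 105 families of smooth Fano threefolds has a rational member with factorial terminal singularities.
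\end{abstract}

\maketitle

\section{Introduction}

A Mori--Fano threefold is a projective threefold with $\bQ$-factorial terminal singularities, Picard number one and ample anti-canonical class. These are the Fano threefolds that occur as ends of Sarkisov links \cite{Co95}. All varieties in this article are defined over $\bC$.

Arap, Cutrone and Marshburn \cite{ACM17} studied which numerical links between smooth Fano threefolds are realized, as a step towards classifying birational maps between Fano threefolds. A chain of links that starts at a smooth threefold can pass through singular ones, and one would like to know which of them can be reached from $\bP^3$. A Gorenstein terminal Fano threefold is smoothable \cite{Nam97}, so it has the numerical invariants of one of the 105 smooth families. We ask which families occur for \emph{rational} factorial threefolds.

It has been expected that the families of lowest degree do not occur. Smooth quartics and sextic double solids are birationally rigid (\cite{IM71}, \cite{Isk80}). Corti and Mella \cite{CM04} found factorial terminal quartics with exactly two Mori fibre space models, and Ahmadinezhad and Kaloghiros conjectured that no factorial terminal quartic is rational \cite[Conj.1.3]{AK16}.

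Sextic double solids have degree $2$, the least possible in the Gorenstein case. Factorial ones stay rigid when they acquire nodes \cite{CP10}, $cA_1$ points \cite{KOPP} or ordinary $cA_2$ points \cite{KOP}. Paemurru \cite{Pae} showed that a general $cA_n$ point with $4\le n\le 8$ initiates a link to another Mori fibre space. Massarenti \cite{Ma26} recently found a factorial terminal sextic double solid that is unirational, with a parametrization of degree nine. To our knowledge, every rational terminal example found so far is non-factorial.

\begin{dfn}
A \emph{rational factorial member} of a family of smooth Fano threefolds is a rational Fano threefold with at worst factorial terminal singularities that is a flat limit of members of the family.
\end{dfn}

We prove the following results.

\begin{thm}[=Theorem \ref{thmA}]
There exists a rational double cover of $\bP^3$, branched along a sextic surface, that is factorial and has only terminal singularities of type $cA$.
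\end{thm}

\begin{thm}[=Theorem \ref{thmB}]
Each of the 105 families of smooth Fano threefolds has a rational factorial member. In particular, for each of the 17 families of Picard number one, a chain of Sarkisov links joins $\bP^3$ to a Mori--Fano threefold that is smoothed by that family.
\end{thm}

The first theorem is the main case of the second. The quartic that we use for the second contradicts \cite[Conj.1.3]{AK16}. The cases of index two and of genus $8$ are classical or follow from \cite{Pr19}, and are included for completeness. The Appendix lists all the constructions.

The \emph{rank} of a singular point of a hypersurface is the rank of the quadratic part of its local equation. An isolated threefold singular point of rank at least $2$ is of type $cA$, hence terminal \cite{Re83}. A $\bQ$-factorial Gorenstein terminal threefold is factorial \cite[Lem.5.1]{Ka88}. We use both facts without further mention.

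\section{Preliminaries}

\begin{lem}\label{conic}
Let $S$ be a smooth surface and let $Z$ be a family of conics in a $\bP^2$-bundle $\bP(\ms{E})$ over $S$, no fibre being the whole plane. Suppose that
\begin{enumerate}
\item the discriminant curve $\Delta$ is reduced and irreducible;
\item the two lines over the generic point of $\Delta$ are conjugate;
\item $\Delta$ has multiplicity at most $3$ wherever the fibre is a double line.
\end{enumerate}
Then $Z$ has finitely many singular points, all of rank at least $2$, and $\Cl(Z)\otimes\bQ$ is spanned by $\mathcal{O}(1)$ and $\mathrm{Pic}(S)$.
\end{lem}

\begin{proof}
A singular point of $Z$ is singular on its fibre and lies over a singular point of $\Delta$. A pair of distinct lines thus contains at most one such point, and its rank is at least $2$. Near a double line the equation is
$$y_0^2+Ay_1^2+2By_1y_2+Cy_2^2,$$
with $A,B,C$ in the maximal ideal $\fm$ and $\Delta=AC-B^2$. If $Z$ is singular along the line, then $A,B,C\in\fm^2$. If a point of the line, say $(0:0:1)$, is singular of rank $1$, then $B\in\fm^2$ and $C\in\fm^3$. In both cases $\Delta\in\fm^4$, contrary to (3).

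The class $\mathcal{O}(1)$ spans the rational class group of the generic fibre. By (1) and (2), the preimage of every irreducible curve on $S$ is irreducible. This gives the last assertion.
\end{proof}

\begin{lem}\label{three}
Let $K=\bC(s)$ and let $C$ be a smooth conic over $K(\bP^1)$. Suppose that at every closed point of $\bP^1_K$, outside a set of total degree at most $3$, some equation of $C$ reduces to a smooth conic or to two distinct lines defined over the residue field. Then the function field of $C$ is purely transcendental over $\bC$.
\end{lem}

\begin{proof}
The Brauer class of $C$ is unramified at the points with such a reduction. Hence a relatively minimal smooth model $\Sigma\to\bP^1_K$ has at most three singular geometric fibres, and $K_\Sigma^2\ge5$. By Tsen's theorem $\Sigma$ has a $K$-point. A geometrically rational surface with $K_\Sigma^2\ge 5$ and a $K$-point is $K$-rational \cite[\S4]{Isk96}.
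\end{proof}

\begin{lem}\label{lef}
Let $W\subset\bP^N$ be a normal $\bQ$-factorial fourfold with hyperplane class $H$, and let $o\in W$. Suppose that $W$ is not a cone with vertex $o$. Let $\ms{L}$ be a linear system of hypersurface sections with $\dim\Bs\ms{L}\le1$ that contains $\ms{D}+|H-o|$, where $\ms{D}$ has no fixed components. If a general $X\in\ms{L}$ is normal, then it is $\bQ$-factorial.
\end{lem}

\begin{proof}
Outside $\Bs\ms{D}\cup\{o\}$, the projection from $o$ factors through the map $\varphi$ given by $\ms{L}$. So $\varphi$ is generically finite, and the image of every prime divisor has dimension at least $2$. Let $\overline W$ be the normalization of the image in $\bC(W)$, and let $W^\circ$ be a smooth open subset common to $W$ and $\overline W$.

On a normal projective variety of dimension at least $4$, restriction to a general member of a free ample linear system is an isomorphism on class groups \cite{RS06}. Applied to $\overline W$, this shows that $\Cl(W^\circ)\to\Cl(X\cap W^\circ)$ is onto. A prime divisor of $X$ outside $W^\circ$ lies in $X\cap D$ for a divisorial component $D$ of $W\setminus W^\circ$. By Bertini's theorem $X\cap D$ is irreducible, so it is $\bQ$-Cartier. Thus $\Cl(X)$ is generated by $\bQ$-Cartier divisors.
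\end{proof}

\begin{lem}\label{linear}
Let $A,B\in\bC[y_1,\dots,y_4]$ be weighted forms of degrees $d-1$ and $d$ that generate a prime ideal of height two. Then the weighted hypersurface $x_0A+B=0$ is rational, and its homogeneous coordinate ring is a UFD.
\end{lem}

\begin{proof}
The element $A$ is prime in this ring, and inverting it gives $\bC[y_1,\dots,y_4][A^{-1}]$. Apply Nagata's criterion.
\end{proof}

\section{Sextic double solids}\label{sextic}

We begin by compactifying certain affine threefolds. The resulting equations have the shape that Paemurru \cite{Pae} found for sextic double solids with a $cA_8$ point.

\begin{pro}\label{compact}
Let $F,G$ be cubic polynomials on $\bA^3$, with homogeneous parts $F_i,G_i$. Suppose that the plane cubic $F_3=0$ is irreducible, and singular at a point where $F_2G_3\ne0$. Then
$$U=\{t^2+tF+G=0\}\subset\bA^4$$
is the complement of an irreducible hyperplane section in a sextic double solid $X$. Exactly one singular point of $X$ lies outside $U$, and it has rank $2$.
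\end{pro}

\begin{proof}
Choose linear coordinates $\alpha,z_1,z_2$ such that the singular point is $(1:0:0)$ and $F_2(1,0,0)=1$. Then $F_3=\alpha f+g$, where $f,g$ are coprime binary forms of degrees $2$ and $3$. Give $\alpha$ weight $2$ and $z_1,z_2$ weight $1$. We have $F=\alpha(\alpha+f)+F'$, where $F'$ has weighted degree $3$ and leading part $g+\alpha l$ with $l$ linear. Also $G$ has weighted degree $6$ and leading part $c\alpha^3$ with $c\neq0$.

Use $x_0=\alpha+f$ as a coordinate in place of $\alpha$, and homogenize with a variable $x_3$. With $A=x_0x_3-f$ we obtain
$$X=\{t^2+t\big(x_0A+F'^{\,h}(A,z_1,z_2,x_3)\big)+G^h(A,z_1,z_2,x_3)=0\}\subset\bP(1,1,1,1,3).$$
The section $x_3=0$ is
$$t^2+t\big(g-(x_0+l)f\big)-cf^3=0.$$
This equation is linear in $x_0$ with coprime coefficients, so it is irreducible. At a singular point of the section we have $tf=0$, hence $f=0$. Then $t(t+g)=2t+g=0$, so $t=g=0$ and $z_1=z_2=0$. At this point the quadratic part of the equation of $X$ is $t(t+x_3)$.
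\end{proof}

Next we produce such $F$ and $G$ from a conic bundle. Let $\xi,u,\lambda,\ell$ be linear forms and $P_0,P_1$ quadratic forms in $y=(p,q,r)$. Put
\begin{equation}\label{nLP}
n=\mu\xi+u,\qquad L=\mu\lambda+\ell,\qquad P=-\mu^2\xi(\xi+\lambda)+\mu P_1+P_0 .
\end{equation}
Over $S=\{(\sigma,\mu)\in\bA^2:\sigma\ne0\}$ consider the family $Z\subset S\times\bP^2$ of conics
\begin{equation}\label{Z}
C=\sigma^2n^2+\sigma P+nL=0.
\end{equation}
We identify a quadratic form with its symmetric matrix and write $P^*$ for the adjugate. Then $\det C=\sigma\Delta$, where
\begin{equation}\label{Delta}
\Delta=N\sigma^3+D\sigma^2+P^*(n,L)\,\sigma-\tfrac14P(n\times L),\qquad N=P^*(n,n),\quad D=\det P.
\end{equation}
The coefficient of $\mu^2$ in $C$ is the degenerate form
\begin{equation}\label{infty}
(\sigma-1)\,\xi\,(\sigma\xi-\lambda),
\end{equation}
so $\Delta$ has degree at most $5$ in $\mu$. Define
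\begin{gather*}
E=\xi\ell-u\lambda,\qquad F_2=P_1+2u(\xi+\lambda),\qquad F_3=\xi P_0-uP_1-u^2(\xi+\lambda),\\
G_3=\lambda F_2+\xi E,\qquad F=2\lambda-\xi+F_2+F_3,\qquad G=\lambda(\lambda-\xi)+G_3 .
\end{gather*}

\begin{pro}\label{criterion}
Assume the following.
\begin{enumerate}
\item[(a)] The forms $\xi,\lambda,u$ are independent, the conic $E=0$ is smooth, and $F_2\neq 0$ at both points of $\bP^2$ where $\xi=u\lambda=0$.
\item[(b)] The cubic $F_3=0$ is irreducible, and singular at a point where $F_2G_3\ne0$.
\item[(c)] The polynomial $\Delta$ is irreducible, and $N$ has a simple root at which $D\neq0$.
\end{enumerate}
Then the sextic double solid $X$ of Proposition \ref{compact} is birational to $Z$, is factorial, and has only isolated $cA$ points.
\end{pro}

\begin{proof}
\emph{Step 1: the birational map.} Put $x=t+\lambda$. The equation of $U$ reads
$$\Psi=x(x-\xi)+xF_2+\xi E+tF_3=0.$$
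On the set $t\xi x\ne0$ put $\sigma=x/\xi$ and $\mu=(x/t-u)/\xi$, so that $n=x/t$. Substitution gives
$$\frac{t\xi}{\sigma}\,C=\frac{x(x-\xi)(x-\lambda)}{t}+xF_2+\xi E+tF_3=\Psi .$$
Hence $(t,y)\mapsto(\sigma,\mu,[y])$ maps $V=U\setminus\{t\xi x=0\}$ to $Z\setminus\{\xi n(\sigma\xi-\lambda)=0\}$. This map is an isomorphism. For the inverse, scale $y$ so that $n(\sigma\xi-\lambda)=\sigma\xi$ and put $t=\sigma\xi-\lambda$.

\emph{Step 2: the open set $V$.} We check that Lemma \ref{conic} applies to $Z$. On the line $n=0$ we have $C=\sigma P$ and $\xi P=F_3$. Since $F_3$ is irreducible, no fibre is the whole plane. The curve $\Delta$ is irreducible of degree $3$ in $\sigma$, so its multiplicities are at most $3$.

Up to squares, the discriminant of $C$ restricted to $n=0$ is $N$. So the two lines over the generic point of $\Delta$ are conjugate unless $N$ is a square in $\bC(\Delta)$. Let $\mu_0$ be the root in (c). By (\ref{Delta}), the closure of $\Delta$ is smooth at $(\sigma,\mu)=(\infty,\mu_0)$ with local parameter $\mu-\mu_0$. There $N$ has a simple zero, so it is not a square.

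By Lemma \ref{conic}, $V$ has finitely many singular points, all of rank at least $2$, and $\Cl(V)\otimes\bQ=0$.

\emph{Step 3: the surfaces $t=0$ and $x=0$.} These are the surfaces
$$\lambda(\lambda-\xi)+G_3=0\qquad\text{and}\qquad \xi E-\lambda F_3=0$$
in $\bA^3$. Each has the form $f+g=0$ with $f,g$ homogeneous and $\deg g=\deg f+1$. In the second case $f$ and $g$ are coprime by (a) and (b). In the first case $G_3$ restricts to $\xi E$ on $\lambda=0$ and to $\xi(F_2+E)$ on $\lambda=\xi$. Neither restriction is zero, because $E$ is irreducible and $F_2+E=F_2\neq0$ at $\xi=\lambda=0$. So $f,g$ are coprime again, and both surfaces are irreducible.

Away from the origin write $y=k\eta$, with $\eta$ in an affine chart of $\bP^2$. The equation becomes $f(\eta)+kg(\eta)=0$. At a singular point we have $f=g=0$ and $df+k\,dg=0$. If $\xi(\eta)\neq0$, then $df\ne0$, hence $dg\ne0$. In that case $k$ is determined by $\eta$, and the mixed second derivatives in $k$ and $\eta$ show that the rank is at least $2$. Thus, outside $\xi=0$, these two surfaces contain finitely many singular points of $U$, all of rank at least $2$.

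\emph{Step 4: the surface $\xi=0$.} Here $F_3=-u(F_2-u\lambda)$, so $\beta=F_2-2u\lambda$ satisfies $\beta^2=F_2^2+4\lambda F_3$. The surface is the double plane branched along $\phi=F^2-4G$, and
$$\phi(k\eta)=k^4\big(\beta^2+2F_2F_3\,k+F_3^2\,k^2\big).$$
The quadratic in $k$ has discriminant $-16\lambda F_3^3$, which vanishes for only finitely many directions $\eta$. The quadratic is never identically zero, since $\beta=F_3=0$ would give $F_2=u\lambda=0$, contrary to (a). So the curve $\phi=0$ has finitely many singular points, and those other than the origin are double points.

Hence the surface is irreducible and contains finitely many singular points of $U$. Those other than the origin have rank at least $2$. At the origin the quadratic part of $\Psi$ is $x(x-\xi)$.

\emph{Step 5: conclusion.} Together with Proposition \ref{compact}, these steps show that $X$ has only isolated $cA$ points. The complement of $V$ in $U$ consists of three irreducible surfaces, each cut out by one function, so $\Cl(U)\otimes\bQ=0$. The complement of $U$ in $X$ is an irreducible Cartier divisor. Therefore $X$ is $\bQ$-factorial.
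\end{proof}

We now choose the data, depending on a parameter $\kappa$. Put
\begin{gather*}
a=(1-3\mu)p+2\mu q,\qquad b=p+(1-\mu)q+r,\\
R=-3(\mu p-\kappa r)^2+4\mu q\big(\mu p+(1-\mu)q+r\big)+4(3\kappa^2+3\kappa+1)\mu r^2,
\end{gather*}
and
\begin{equation}\label{data}
n=2a+7b,\qquad L=\tfrac19(2a-b),\qquad P=\tfrac13\big(64R+8a^2-88ab+26b^2\big).
\end{equation}
Let $a_1,b_1$ be the coefficients of $\mu$ in $a,b$. The coefficient of $\mu^2$ in $R$ is $-\frac13(a_1^2+8b_1^2)$. So the coefficient of $\mu^2$ in $P$ is
$$-\tfrac19(2a_1+7b_1)(20a_1+62b_1)=-\xi(\xi+\lambda),$$
and the data (\ref{data}) have the form (\ref{nLP}).

\begin{pro}\label{rational}
Suppose that $\kappa(3\kappa+1)\neq0$ and $\Delta\ne0$. Then the conic bundle $Z$ defined by (\ref{data}) is rational.
\end{pro}

\begin{proof}
We first find two triple points of $\Delta$. For a constant $c\neq0$ put
$$Q_c=\frac{3c}{4}n^2+\frac{3}{2c}nL-\frac{1}{4c^3}L^2,\qquad \varepsilon=\sigma-c,\qquad \delta=L-c^2n .$$
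Expanding, we find
\begin{equation}\label{expand}
\frac{C}{\sigma}\equiv\frac1c\Big(n\varepsilon-\frac{\delta}{2c}\Big)^2+(P+Q_c)\pmod{(\varepsilon,\delta)^3}.
\end{equation}

For $c_1=\frac19$ we have $P+Q_{c_1}=\frac{64}{3}R$ and $\delta=\frac{16}{81}(a-b)$. Consider the point $\sigma=c_1$, $\mu=0$, $y=(1,0,0)$. There $\delta$ vanishes, and $R$ vanishes to order two with quadratic part $-3(\mu-\kappa r)^2$. On the fibre, the two squares in (\ref{expand}) are non-zero multiples of $(q+r)^2$ and $r^2$.

For $c_2=-\frac13$ we have $P+Q_{c_2}=\frac{64}{3}(R-2ab)$ and $\delta=-\frac89b$. Consider the point $\sigma=c_2$, $\mu=1$, $y=(0,1,0)$. There $\delta$ vanishes, and $R-2ab$ vanishes to order two with quadratic part $(p+(3\kappa+2)r)^2$. On the fibre, the other square is a non-zero multiple of $(p+r)^2$.

So at each of the two points both $Z$ and its fibre have a singular point of rank exactly $2$. Completing squares in the two fibre coordinates writes the local equation as a non-degenerate binary form plus a unit times $\Delta$. Hence $\Delta$ has multiplicity at least $3$ at $(c_1,0)$ and $(c_2,1)$, and the fibres over these points are pairs of distinct lines.

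Now let $K=\bC(s)$ and identify $\bC(\sigma,\mu)$ with $K(\mu)$ by
$$\sigma=\frac{c_1(1-\mu)+c_2s\mu}{1-\mu+s\mu}.$$
The polynomial $(1-\mu+s\mu)^3\Delta\in K[\mu]$ has degree at most $8$ and is divisible by $\mu^3(\mu-1)^3$. At $\mu=0$ and $\mu=1$ the conic reduces to two distinct lines defined over $K$. The same holds at $\sigma=0$ by (\ref{Z}), and at $\mu=\infty$ by (\ref{infty}). The reduction is smooth at all other points except the $K$-point $\sigma=\infty$ and the zeros of a polynomial of degree at most $2$. Lemma \ref{three} applies.
\end{proof}

The cubic $F_3$ must be singular, which is an algebraic condition on $\kappa$. We solve it $11$-adically, so that the other conditions can be checked modulo $11$. Fix an embedding $\overline{\bQ}_{11}\subset\bC$.

\begin{pro}\label{hensel}
There is a $\kappa\in\bZ_{11}$ with $\kappa\equiv5\pmod{11}$ for which the data (\ref{data}) satisfy conditions (a), (b) and (c).
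\end{pro}

\begin{proof}
For $\kappa=5$ we have, over $\bF_{11}$, $P=3R-a^2+5b^2$ and
\begin{align*}
\xi&=5p+8q,\qquad u=9p+7q+7r,\qquad \lambda=3p+3q,\qquad \ell=5p+6q+6r,\\
P_0&=4p^2-pq-pr+5q^2-qr,\\
P_1&=6p^2+8pq+2pr+2q^2+2qr+3r^2,\\
E&=9p^2+9pr+5q^2+5qr,\\
F_2&=7p^2+10pq+4pr+2q^2+2qr+3r^2,\\
F_3&=5p^2q+5p^2r+2pq^2+6pqr+7pr^2+4q^3+8q^2r+9qr^2+r^3 .
\end{align*}

(a) The forms $\xi,\lambda,u$ are independent and $E$ is non-degenerate. The points with $\xi=u\lambda=0$ are $(0,0,1)$ and $(1,9,7)$, and $F_2$ takes the values $3$ and $10$ there. So (a) holds for every $\kappa\equiv5$.

(b) We have
$$F_3(2+v,\,8+w,\,1)=(v^2+3vw+9w^2)+w(5v^2+2vw+4w^2).$$
The first form is non-degenerate and coprime to the second. So the cubic is absolutely irreducible with a node at $(2,8,1)$. At this point $F_2=2$, $G_3=6$ and $\partial F_3/\partial\kappa=5$. Hence the system
$$F_3=\partial_pF_3=\partial_qF_3=0,\qquad r=1,$$
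has non-zero Jacobian with respect to $(p,q,\kappa)$ at $(2,8,5)$. By Hensel's lemma it has a solution in $\bZ_{11}^3$ lifting $(2,8,5)$. This defines $\kappa$, and (b) holds for it.

(c) Over $\bF_{11}$ the matrix of $P$ is
$$\begin{pmatrix}4\mu^2+6\mu+4&\mu^2+4\mu+5&\mu+5\\ \mu^2+4\mu+5&2\mu+5&\mu+5\\ \mu+5&\mu+5&3\mu\end{pmatrix},$$
and (\ref{Delta}) gives
\begin{align*}
\Delta={}&5(\mu-5)^2(\mu^2+\mu+6)\,\sigma^3+(8\mu^5+9\mu^4+9\mu^3+6\mu+3)\,\sigma^2\\
&+(6\mu^5+3\mu^3+6\mu^2+8\mu+7)\,\sigma+(8\mu^5+8\mu^4+5\mu^3+\mu^2+4\mu+3).
\end{align*}
The factor $\mu^2+\mu+6$ is irreducible, $D\equiv3\mu+8$ modulo it, and $D(5)=4$. So $N$ and $D$ are coprime, and a root of $\mu^2+\mu+6$ lifts to a simple root of $N$ with $D\ne0$.

At $\mu=-1$ we get $2\sigma^3+7\sigma+6$, which has no root in $\bF_{11}$. Since $N$ and $D$ are coprime, $\Delta$ is irreducible over $\bF_{11}$. At $\mu=3$ we get $8\sigma^3+7\sigma+1$, which has the simple root $9$. An irreducible curve with a smooth rational point is absolutely irreducible. Finally, the reduction has the largest possible bidegree $(3,5)$, so $\Delta$ is absolutely irreducible in characteristic zero by Gauss's lemma.
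\end{proof}

\begin{thm}\label{thmA}
There exists a rational factorial sextic double solid with only terminal singularities of type $cA$.
\end{thm}

\begin{proof}
Take $\kappa$ from Proposition \ref{hensel}. Then $\kappa(3\kappa+1)$ is an $11$-adic unit, and Propositions \ref{criterion} and \ref{rational} apply.
\end{proof}

\begin{rem}
The solution found in Proposition \ref{hensel} is isolated, so $\kappa$ is algebraic and the threefold is defined over a number field.
\end{rem}

\section{Index one Fano threefolds of higher genus}

The equation in the next proposition is built from a product of two quadrics, as in the examples of \cite{AK16}.

\begin{pro}\label{quartic}
The quartic $X\subset\bP^4$ given by
$$(x_0x+2x^2-u^2)(x_0y+z^2-2xu)+2zy(y^2-x^2)+2ux^3+x^3y+(y^2-x^2)^2=0$$
is terminal, factorial and rational.
\end{pro}

\begin{proof}
The section $x=0$ is the irreducible surface $u^2(x_0y+z^2)=2zy^3+y^4$. The only singular points of $X$ on it are the coordinate points $x_0=1$ and $z=1$, and they have ranks $2$ and $3$.

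In the chart $x=1$ put $\alpha=x_0+2-u^2$ and $d=y^2-1$. The equation becomes
$$\alpha(z^2+yu^2)+2yd\,z+2(1-\alpha)u+y(\alpha-1)^2+d^2=0 .$$
The section $\alpha=0$ is smooth and irreducible. Its complement is the affine part of a conic bundle over $\{(y,\alpha):\alpha\neq0\}$, with determinant $\alpha\Delta$, where
$$\Delta=(\alpha-1)^2(\alpha y^2-1)+yd^2(\alpha-y^2).$$
The substitution $\alpha=1+sd$ gives
\begin{equation}\label{residual}
\Delta=d^3\big(s^3y^2+(s-1)y+s^2\big).
\end{equation}
The last factor is irreducible because $(s-1)^2-4s^5$ is not a square. As $\Delta$ has no factor in $\bC[y]$, it is irreducible too. It is cubic in $\alpha$, so its multiplicities are at most $3$. The function $y$ has degree $3$ on $\Delta$, so it is not a square there, and the two lines over the generic point are conjugate. Lemma \ref{conic} now shows, as in Step 5 above, that $X$ is terminal and factorial.

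Consider the conic over $K(y)$, where $K=\bC(s)$. It reduces to two distinct lines defined over the residue field at $y=\pm1$ and at $\alpha=0$. The other possible bad points are $y=\infty$ and the zeros of the last factor of (\ref{residual}). By Lemma \ref{three}, $X$ is rational.
\end{proof}

\begin{pro}\label{genus}
The families of index one, Picard number one and genus $4$, $5$, $6$ and $8$ have rational factorial members.
\end{pro}

\begin{proof}
For genus $4$, $5$ and $6$ we take a general $X\in\ms{L}$ on a fourfold $W$ as in Lemma \ref{lef}. In each case $X$ has a singular point of rank $2$ at $o$. By Bertini's theorem and Lemma \ref{lef}, it suffices to check that $X$ is smooth along $\Bs\ms{L}\setminus\{o\}$ and is rational. In the first two cases $o$ is the coordinate point $x_0=1$, and $M$ is the space of linear forms vanishing at $o$.

\emph{Genus 4.} Use coordinates $x_0,x,z_1,\dots,z_4$ on $\bP^5$, and let $m_1,\dots,m_4$ be pairwise independent linear forms in $z_3,z_4$. Let $W$ be the smooth quadric $x_0x=m_1m_2+z_1z_2$. Let $\ms{L}$ be spanned by
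$$x_0z_1z_2-z_1m_1m_3-z_2m_2m_4+xm_3m_4\qquad\text{and}\qquad\langle x,z_1,z_2\rangle^2\cdot M .$$
The base locus is the pair of lines $x=z_1=z_2=m_1m_2=0$. Along the line $m_1=0$ the two equations have differentials $x_0\,dx-m_2\,dm_1$ and $m_4(m_3\,dx-m_2\,dz_2)$. These are independent away from $o$, and the other line is symmetric.

In the chart $x=1$, the threefold is a conic in $z_3,z_4$ over $\bC(z_1,z_2)$ with quadratic part $(z_1m_1-m_4)(z_2m_2-m_3)$. Its equation is linear in each of these two factors, so $X$ is rational.

\emph{Genus 5.} Use coordinates $x_0,x,y,z_1,\dots,z_4$ on $\bP^6$ and put $J=\langle x,y,z_1,z_2\rangle$. For general $g_1,g_2\in J\cdot M$ consider
$$z_1z_2+xz_3+yz_4=0,\qquad x_0x=z_3z_4+g_1,\qquad x_0y=-z_3^2+g_2 .$$
Let $W$ be given by the first two equations. Their differentials are independent along the lines $J=z_3z_4=0$ away from $o$. So $W$ is a complete intersection fourfold that is singular only at $o$, and it is factorial by \cite[Exp.XI]{Gr68}. The third equation moves in a system whose base locus is the line $J=z_3=0$. Along it the three differentials are independent away from $o$, because $g_2$ contains the monomial $z_1z_4$.

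In the chart $x=1$ eliminate $x_0$ and $z_3=-z_1z_2-yz_4$. The remaining equation is $z_1z_2z_3=yg_1-g_2$. It has degree one in $z_4$, so $X$ is rational.

\emph{Genus 6.} Let $W\subset\bP^7$ be a general codimension two linear section of the Grassmannian $\mathbb{G}(1,4)$ through a point $o$. Let $\ms{D}$ be the net of hyperplanes tangent to $W$ at $o$. Its base scheme is the cone over a twisted cubic. Let $\ms{L}$ be spanned by $\ms{D}+|H-o|$ and $h_1h_2$, where $h_1,h_2$ are general linear forms vanishing at $o$. Away from $o$ the base scheme of $\ms{L}$ is a smooth curve, made up of six lines. As $W$ is a smooth fourfold, $X$ is smooth there.

The net $\ms{D}$ sends a line of $\bP^4$ to the hyperplane that it spans with the line $o$. Its general fibre on $W$ is a smooth quadric surface through $o$. On it $X$ cuts out a curve of bidegree $(2,2)$, which is irreducible by Bertini's theorem. This curve has a node at $o$ with branches tangent to $h_1=0$ and $h_2=0$. So the generic fibre of $X\dashrightarrow\bP^2$ has genus zero and its normalization has a rational point. Hence $X$ is rational.

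\emph{Genus 8.} Let $X$ be a nodal member of a Lefschetz pencil of hyperplane sections on a smooth four-dimensional linear section of $\mathbb{G}(1,5)$. The fourfold has $b_3=0$ and a smooth member has $b_3=10$, so the vanishing cycles are rationally non-zero. Hence $b_4(X)=b_2(X)=1$, and $X$ is $\bQ$-factorial \cite[Thm.3.2]{NS95}. A singular $\bQ$-factorial Gorenstein terminal Fano threefold of genus $8$ with $\mathrm{Pic}(X)=\bZ K_X$ is rational by \cite[Thm.1.1]{Pr19}.
\end{proof}

\section{Del Pezzo threefolds and higher Picard number}

\begin{pro}\label{delpezzo}
The families of del Pezzo threefolds $V_1$, $V_2$ and $V_3$ have rational factorial members.
\end{pro}

\begin{proof}
Take the hypersurfaces $x_0A+B=0$ of degree $6$ in $\bP(1,1,1,2,3)$, degree $4$ in $\bP(1,1,1,1,2)$ and degree $3$ in $\bP^4$. Here $x_0$ has weight one, and $A,B$ are general forms in the other variables. The curve $A=B=0$ is quasi-smooth and connected. So the only singular point is the coordinate point $x_0=1$, where the rank is $2$, $2$ and $4$, respectively. Apply Lemma \ref{linear}.
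\end{proof}

We use the Mori--Mukai numbering of \cite[Ch.12]{IP99}.

\begin{pro}\label{higher}
The families 2-1, 2-2, 2-3, 2-5, 2-6, 2-8, 2-11 and 3-1 have rational factorial members.
\end{pro}

\begin{proof}
\emph{Families 2-1, 2-3, 2-5, 2-11.} Blow up a threefold from Proposition \ref{delpezzo} along the intersection of two general members of $|{-}\frac12K|$, or blow up the cubic along a general line. The centre is smooth and avoids the singular point. If $H$ is the pull-back of $-\frac12K$ and $E$ is the exceptional divisor, then the anti-canonical class $H+(H-E)$ is ample, as in the smooth case.

\emph{Family 2-2.} Put
$$f=z^4+k,\qquad g=z(xz^2+y^3),\qquad h=x(xz^2+2y^3),$$
where $k$ is a general plane quartic with a triple point at $o=(0:0:1)$. The double cover $w^2=fs_0^2+2gs_0s_1+hs_1^2$ of $\bP^1\times\bP^2$ is a conic bundle over $\bP^2$ with discriminant $\Delta=y^6z^2-kh$. It has no double lines, since $f,g,h$ have no common zero.

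By Bertini's theorem, $\Delta$ is reduced and its preimage on the double plane $w^2=h$ is irreducible. So $h$ is not a square on $\Delta$, and Lemma \ref{conic} applies. The octic $\Delta$ has multiplicity $5$ at $o$, and the fibre over $o$ is $w^2=s_0^2$. Apply Lemma \ref{three} to the pencil of lines through $o$.

\emph{Family 2-6.} Repeat the genus $6$ argument on $W=\bP^2\times\bP^2\subset\bP^8$. The tangent hyperplanes at $o$ now cut out two planes, and $\Bs\ms{L}$ consists of four lines. The quadric surfaces through $o$ are the products of two lines, and they are parametrized by $\bP^1\times\bP^1$.

\emph{Family 2-8.} Take the double solid $w^2=x_0f_3+f_4$. Here $f_3,f_4$ are general forms in $x_1,x_2,x_3$ such that $f_3$ vanishes and $f_4$ is singular at $(1:0:0)$. Its singular points are a $cD_4$ point at $x_0=1$ and a node at $x_1=1$. It is rational and factorial by Lemma \ref{linear}. The blow-up of the node is the required member.

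\emph{Family 3-1.} Take the double cover of $(\bP^1)^3$ with affine equation $w^2=f_2+f_3$. Here $f_2,f_3$ are general forms in $x,y,z$, and $f_3$ has no terms $x^3,y^3,z^3$. The branch surface has a node at the origin and an ordinary triple point at $(\infty,\infty,\infty)$. It is smooth at the other points of the three base lines through the triple point, and elsewhere by Bertini's theorem. So the cover has one node and one $cD_4$ point.

The affine part is the chart $e\neq0$ of the cubic $e(w^2-f_2)=f_3$. By Lemma \ref{linear} it is rational and has trivial class group. Its complement consists of three irreducible Cartier divisors, so the cover is factorial.
\end{proof}

\begin{thm}\label{thmB}
Each of the 105 families of smooth Fano threefolds has a rational factorial member.
\end{thm}

\begin{proof}
Every family not listed in the Appendix has rational smooth members \cite[Ch.12]{IP99}. The listed ones are covered by Theorem \ref{thmA} and Propositions \ref{quartic}, \ref{genus}, \ref{delpezzo} and \ref{higher}. In Picard number one these members are Mori--Fano threefolds, so by \cite{Co95} each is joined to $\bP^3$ by Sarkisov links.
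\end{proof}

\begin{rem}
We do not classify the rational factorial members of any family. We also leave open the same question for non-Gorenstein families, such as the other weighted hypersurfaces of index one.
\end{rem}

\section{Appendix}

The table lists the families whose general smooth member is irrational, with the source of rationality for the member constructed here.

\begin{center}
\begin{tabular}{|l|c|l|c|}
\hline
Family & $-K^3$ & Source of rationality & Ref \\ \hline\hline
genus 2 & 2 & two triple points on the discriminant & \ref{thmA}\\ \hline
genus 3 & 4 & two triple points on the discriminant & \ref{quartic}\\ \hline
genus 4, 6 & 6, 10 & rational curves with a section & \ref{genus}\\ \hline
genus 5 & 8 & equation linear in one variable & \ref{genus}\\ \hline
genus 8 & 14 & \cite{Pr19} & \ref{genus}\\ \hline
$V_1$, $V_2$, $V_3$ & 8, 16, 24 & equation linear in one variable & \ref{delpezzo}\\ \hline
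2-1, 2-3, 2-5 & 4, 8, 12 & blow-ups of $V_1$, $V_2$, $V_3$ & \ref{higher}\\ \hline
2-2 & 6 & quintuple point on the discriminant & \ref{higher}\\ \hline
2-6 & 12 & rational curves with a section & \ref{higher}\\ \hline
2-8, 2-11 & 14, 18 & blow-ups of $V_2$, $V_3$ & \ref{higher}\\ \hline
3-1 & 12 & birational to a nodal cubic & \ref{higher}\\ \hline
\end{tabular}
\end{center}

\end{document}
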